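# Directed polymers in two dimensions are localized and superdiffusive at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Brownian directed polymer in a Gaussian environment that is white in time and has finite range in space. In two space dimensions, at every disorder strength, we prove the two qualitative predictions of the strong-disorder theory. First, at each time the polymer lies in a single random region of bounded size, uniformly in its length. This is the favorite region conjecture for this model. Second, the polymer is superdiffusive: at time $T$ its endpoint is spread over distances of order at least $\sqrt T(\log T)^{1/16}$. It follows that the height of the $(2+1)$-dimensional KPZ equation is not tight under any centering. The localization theorem also holds in dimension one. The proofs use neither integrability nor an invariant measure.

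## 1. Introduction

### 1.1 The model

Let $d\in\{1,2\}$; the main case is $d=2$. Let $\xi$ be white noise on $\mathbb R\times\mathbb R^d$, with probability $\mathbb P$ and expectation $\mathbb E$. Let $\varphi$ be a smooth probability density supported in the unit ball. For a time interval $J$ and a continuous path $B$, put
$$H_J(B)=\int_J\int_{\mathbb R^d}\varphi(x-B_t)\,\xi(dt,dx).$$
Let $P$ be the law on $[0,T]$ of Brownian motion from $0$ (the *free* case) or of the Brownian bridge from $0$ to $0$ (the *pinned* case). The polymer measure at inverse temperature $\beta>0$ is
$$\mu(dB)=Z^{-1}e^{\beta H_{[0,T]}(B)}P(dB).$$
In the free case $\log Z$ has, up to an additive constant, the law of $h(T,0)$, where $h$ solves the KPZ equation
$$\partial_th=\tfrac12\Delta h+\tfrac12|\nabla h|^2+\beta\,\varphi*\xi,\qquad h(0,\cdot)=0.$$

For $d=2$, this is a diffusive rescaling of the regularized model from which Clark and Mian [CM] construct the polymer measures of the critical stochastic heat flow [CSZ, T]. They work in the critical window $\beta^2\sim4\pi/\log T$, where disorder first affects the path on the diffusive scale. We study the regime beyond that window, in particular fixed $\beta$. There the polymer has long been predicted to be localized and superdiffusive; see [FH] and [DZ, §1.1].

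### 1.2 Results

Let $B,B'$ be two independent samples from $\mu$, called replicas, and let $X=B-B'$. Write $\langle\cdot\rangle$ for the average over the replicas, $\mathbf E=\mathbb E\langle\cdot\rangle$, and $\mathbf P$ for the corresponding probability.

Fix any $\beta_0<\infty$ and let $0<\beta\le\beta_0$. Constants $c,C$ depend only on $\varphi$ and $\beta_0$. Set
$$D(x)=(\beta^4\log x)^{1/8}.$$

**Theorem 1 (favorite region).** In both the free and pinned cases, for all $T>0$, $s\in[0,T]$ and $\ell\ge2$,
$$\mathbf P(|B_s-B'_s|>\ell)\le C/D(\ell).$$
Consequently, if $b_s$ is a coordinatewise median of $B_s$ under $\mu$, then
$$\mathbb E\,\mu(|B_s-b_s|>2\ell)\le C/D(\ell).$$

The bound does not depend on $s$ or $T$, and no time average is taken.

**Theorem 2 (superdiffusivity).** Let $v=s$ in the free case and $v=s(T-s)/T$ in the pinned case. If $v\ge2$, then for every unit vector $e$, every $y\in\mathbb R$ and every $L>0$,
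$$\mathbf P(|e\cdot B_s-y|\le L)\le \frac{CL}{\sqrt{v\,D(v)}}.$$
In particular, in the free case with $T\ge2$,
$$\mathbf E|B_T|^2\ge c\,T(\beta^4\log T)^{1/8}.$$
For fixed $\beta$, we also have $\mu(|B_T|\le L_T)\to0$ in probability whenever $L_T=o(\sqrt T(\log T)^{1/16})$.

**Theorem 3 (diverging height fluctuations).** In the free case, for $T\ge2$ and $K\ge1$,
$$\sup_y\,\mathbb P(|\log Z-y|\le K)\le C\,\big(K/D(T)\big)^{1/3}.$$

The rates are not expected to be sharp. Power laws are conjectured, and we do not prove them. Our bounds are informative whenever $\beta^4\log T\to\infty$, so they do not reach down to the critical window. The proof uses shear invariance and does not cover the nearest-neighbor lattice model.

### 1.3 Previous results

*Localization.* Carmona–Hu [CH] and Comets–Shiga–Yoshida [CSY] showed that favorite sites carry positive mass. Bates and Chatterjee [BC] proved that the endpoint law at low temperature is asymptotically purely atomic in a Cesàro sense. They also proved that it concentrates in a bounded region along a set of times of positive density. See [BS, BM] for continuous space. These results allow the mass to split among many distant regions. To our knowledge, the favorite region conjecture was known only for exactly solvable models in $d=1$: the stationary log-gamma polymer [CN] and the continuum directed polymer [DZ].

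*Superdiffusivity.* In $d=1$, the lower bound $3/5$ on the wandering exponent is due to Petermann [P] and Bezerra–Tindel–Viens [BTV]. Mejane [M] proved the upper bound $3/4$ in all dimensions. For $d\ge2$, Lacoin [L2] proved superdiffusivity when the spatial covariance decays like $|x|^{-\theta}$ with $\theta<2$. That argument gives nothing beyond diffusive behavior for short-range disorder. Logarithmic superdiffusivity is known for several two-dimensional systems with an explicit invariant measure [LQSY, CET]. No such measure is known for the isotropic KPZ equation.

*Recent work in $d=2$.* The lattice free energy is now known up to constants [BCT, BN], and the KPZ process has been constructed in the critical window [B+]. The superdiffusive scale found in [BCT] is the scale on which the unnormalized partition function averages out. It is not a bound on the path under $\mu$.

We know of no earlier proof of Theorem 1 or Theorem 2 for a two-dimensional polymer with short-range, light-tailed disorder.

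### 1.4 Method

Theorem 1 follows from two statements that exclude each other's hypotheses.

1. **Replicas that are far apart move diffusively** (§3). Distant parts of the environment can be sheared independently. This bounds the increments of each replica on the event that the two are separated.
2. **Diffusive replicas cannot be far apart** (§4). In $d\le2$, a diffusive path is strongly coupled to a multiscale quadratic form of the noise. Gaussian integration by parts turns this into a bound on the probability of separation.

The second step needs a bound on the number of places from which the polymer can enter a time window. In §5 we obtain it from localization at a much larger distance. This closes an induction on scales (§6). Theorems 2 and 3 then follow by shearing once more (§7).

The shear identity of §2 is classical [SVBO]; see also [GK, (5.4)]. The link between rare separation and superdiffusivity is the droplet heuristic of Fisher and Huse [FH]. The use of quadratic forms of the noise and coarse-graining in $d=2$ goes back to Lacoin's bound on the free energy [L1].

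### 1.5 Gaussian tools

Let $\Phi_B(t,x)=\mathbf 1_J(t)\varphi(x-B_t)$, so that $\|\Phi_B\|_{L^2}^2=\|\varphi\|_{L^2}^2|J|$. For a deterministic probability measure $\pi$ on paths, the functional $\log\int e^{\beta H_J}d\pi$ is smooth under $L^2$ shifts of $\xi$. Its gradient is $\beta$ times the Gibbs mean of $\Phi_B$. Its Hessian is $\beta^2$ times the Gibbs covariance.

We use four standard facts about functionals $F$ of white noise [Bo, J].

- **(G1)** If $\|\nabla F\|\le K$, then $\mathbb E|F-\mathbb EF|^4\le CK^4$.
- **(G2)** If $F>0$, then $\mathbb E[F\log(F/\mathbb EF)]\le\frac12\mathbb E[\|\nabla F\|^2/F]$.
- **(G3)** If $F$ has bounded first and second derivatives, then $\mathbb E[F\,(\xi(Q)^2-|Q|)]=\mathbb E[\partial_Q^2F]$. Here $\partial_Q$ is the derivative in the direction $\mathbf 1_Q$.
- **(G4)** If $Y$ is in the second Wiener chaos and $\mathbb EY^2\le4$, then $\mathbb Ee^{c_*|Y|}\le2$ for a universal $c_*>0$.

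We also need the following bound. If $U(B)$ is a centered Gaussian field with variances at most $\sigma^2$, then Jensen's inequality in the denominator gives
$$\mathbb E\,\frac{\int_{\mathcal F}e^U d\pi}{\int e^Ud\pi}\le\int_{\mathcal F}\mathbb E\,e^{U(B)-\int Ud\pi}\,\pi(dB)\le e^{2\sigma^2}\pi(\mathcal F).\tag{1.1}$$

Let $\nu_J$ be the probability measure proportional to $e^{\beta(H_{[0,T]}-H_J)}P$. This is the polymer with the noise in $J$ removed, and it is independent of that noise. Below, $\|f\|$ is the norm in $L^2(dt)$ and $\|\cdot\|_p$ is the norm in $L^p(\mathbf P)$.

## 2. Shear invariance

A *tilt* is a deterministic step function $f:[0,T]\to\mathbb R^d$. In the pinned case we also require $\int f=0$. Put
$$g_f(t)=\int_0^tf,\qquad M_f=\int f\cdot dB,\qquad \xi^f(t,x)=\xi(t,x+g_f(t)).$$
Then $\xi^f$ is again white noise, and $H_J(B+g_f;\xi)=H_J(B;\xi^f)$. The Cameron–Martin formula gives
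$$\Lambda(f):=\log\langle e^{M_f}\rangle=\tfrac12\|f\|^2+\log Z(\xi^f)-\log Z(\xi).\tag{2.1}$$
It also shows that the tilted measure $\mu^f\propto e^{M_f}\mu$ is the law of $B+g_f$, where $B$ is sampled from the polymer in the environment $\xi^f$.

**Lemma 2.1.** For every tilt $f$ we have $\mathbb E\operatorname{Var}_\mu(M_f)\le\|f\|^2$. Consequently,
$$\mathbf E|X_u-X_s|^2\le4|u-s|.$$

*Proof.* The variable $\theta^{-2}(\Lambda(\theta f)+\Lambda(-\theta f))$ is nonnegative, and by (2.1) its mean is $\|f\|^2$. It tends to $\operatorname{Var}_\mu(M_f)$ as $\theta\to0$. Fatou's lemma gives the first claim.

For the second, take $f=e\mathbf 1_{[s,u]}$ for each coordinate vector $e$. In the pinned case subtract the mean of $f$, which leaves $M_f$ unchanged and decreases $\|f\|$. ∎

A single replica satisfies a weaker bound.

**Lemma 2.2.** Let $f$ be a tilt supported in an interval $J$ of length $\rho$. Suppose that $\int f=0$ or that $J=[0,T]$. Then
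$$\|M_f\|_4\le C(1+\rho^{1/4})\|f\|.\tag{2.2}$$
Moreover, for $0\le s<s+r\le T$,
$$\|B_{s+r}-B_s\|_4\le C(r^{1/2}+r^{3/4}).\tag{2.3}$$

*Proof.* By homogeneity assume $\|f\|^2=1+\sqrt\rho$. The noises $\xi^f$ and $\xi$ agree on $[0,T]\setminus J$. Given the noise there, $\log Z(\xi^f)$ and $\log Z(\xi)$ have the same law, and each has gradient of norm at most $C\sqrt\rho$. By (G1) and (2.1),
$$\|\Lambda(f)\|_4\le C(1+\sqrt\rho).$$
Since $\mathbf Ee^{M_f-\Lambda(f)}=1$, the positive part of $M_f-\Lambda(f)$ has $L^4$ norm at most $C$. Applying this to $f$ and $-f$ gives (2.2).

For (2.3), let $V(J)$ be the increment of $e\cdot B$ over $J$, divided by $|J|$. Given an interval $I\supset J_0=[s,s+r]$, choose intervals $J_0\subset J_1\subset\dots\subset J_k=I$ with $|J_{i+1}|=\min(2|J_i|,|I|)$. Then
$$V(J_0)=V(I)+\sum_{i<k}M_{f_i},\qquad f_i=e\Big(\frac{\mathbf 1_{J_i}}{|J_i|}-\frac{\mathbf 1_{J_{i+1}}}{|J_{i+1}|}\Big).\tag{2.4}$$
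Each $f_i$ has mean zero, is supported in $J_{i+1}$, and satisfies $\|f_i\|^2\le(2^ir)^{-1}$.

Take $I=[0,T]$. Then $V(I)=M_{e/T}$ in the free case and $V(I)=0$ in the pinned case. Summing (2.2) gives $\|V(J_0)\|_4\le C(r^{-1/2}+r^{-1/4})$, which is (2.3). ∎

## 3. Separated replicas move diffusively

On the event that the replicas are far apart, the factor $\rho^{1/4}$ in (2.2) disappears from the second moment.

**Proposition 3.1.** Let $f$ be a mean-zero tilt supported in $J=[a,b]$, where $\rho=b-a\ge1$. If $L\ge\rho^4$, then
$$\mathbf E\big[M_f^2;\,|X_a|>L\big]\le C\|f\|^2.$$

*Proof.* Assume $\|f\|=1$, and write $M=M_f(B)$ and $M'=M_f(B')$. By (2.2) we may assume that $L$ exceeds a large constant.

*Step 1: confining the path to a cube.* Partition $\mathbb R^d$ into a grid of cubes of side $L/2$. Let $A(B)$ be the cube containing $B_a$. Note that $|X_a|>L$ implies $A(B)\ne A(B')$. Define two events:

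- $\mathcal E$: both $B_a$ and $B_b$ are at distance greater than $\sqrt L+1$ from the complement of $A(B)$.
- $\mathcal F$: during $J$, the path stays within $\sqrt L$ of the linear interpolation between $B_a$ and $B_b$.

Averaged over translates of the grid, $\mathbf P(B\notin\mathcal E)$ is at most $C(\sqrt L+1+\mathbf E|B_b-B_a|)/L$. By (2.3), we can therefore fix a grid with
$$\mathbf P(B\notin\mathcal E)\le CL^{-1/2}.$$
In particular $P(\mathcal E)>0$. On $\mathcal E\cap\mathcal F$, convexity of the cube shows that $H_J(B)$ involves only the noise in $J\times A(B)$.

*Step 2: a separate environment for each cube.* For each cube $A$, let $\xi_A$ be a white noise on $J\times\mathbb R^d$ that equals $\xi$ on $J\times A$ and a fresh independent noise elsewhere. The $\xi_A$ are mutually independent, and $\mathbb E$ now includes them. Define
$$\tilde\mu(dB)\propto\exp\big(\beta H_J(B;\xi_{A(B)})\big)\,\nu_J(dB\mid\mathcal E).$$

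Under both $\nu_J$ and $\nu_J(\cdot\mid\mathcal E)$, the path on $J$ is a Brownian bridge given the rest of the path. So both measures give $\mathcal F^c$ mass at most $4e^{-L/\rho}$. By (1.1),
$$\mathbb E\mu(\mathcal F^c)+\mathbb E\tilde\mu(\mathcal F^c)\le8e^{C\rho-L/\rho}\le CL^{-1/2}.$$
The measures $\mu$ and $\tilde\mu$ coincide after conditioning on $\mathcal E\cap\mathcal F$. Hence
$$\mathbb E\,d_{\rm TV}(\mu^{\otimes2},\tilde\mu^{\otimes2})\le CL^{-1/2}.\tag{3.1}$$

*Step 3: shearing the cubes independently.* Fix signs $\varepsilon_A\in\{\pm1\}$ and $\theta\in\mathbb R$. The function $g_f$ vanishes outside $(a,b)$. So adding a multiple of it to $B$ preserves $\mathcal E$, $A(B)$ and the energy outside $J$.

Apply the Cameron–Martin formula separately on each event $\{A(B)=A\}$. Inserting the factor $\exp(\theta\varepsilon_{A(B)}M-\theta^2/2)$ in the partition function of $\tilde\mu$ then amounts to shearing each $\xi_A$ by the tilt $\theta\varepsilon_Af$. This preserves the joint law of the $\xi_A$. Therefore
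$$\mathbb E\log\int e^{\theta\varepsilon_{A(B)}M}d\tilde\mu=\theta^2/2.$$
As in Lemma 2.1, it follows that
$$\tfrac12\,\mathbb E\int\big(\varepsilon_{A(B)}M-\varepsilon_{A(B')}M'\big)^2d\tilde\mu^{\otimes2}\le1.$$
Now average over independent uniform signs. When $A(B)\ne A(B')$, the integrand averages to $M^2+M'^2$. By the symmetry between the replicas,
$$\mathbb E\int M^2\,\mathbf 1_{\{A(B)\ne A(B')\}}\,d\tilde\mu^{\otimes2}\le1.\tag{3.2}$$

Finally, $M^2\le\min(M^2,\rho)+M^4/\rho$, and $\mathbf EM^4\le C\rho$ by (2.2). With (3.1) and (3.2), this gives
$$\mathbf E[M^2;|X_a|>L]\le1+C\rho L^{-1/2}+C\le C.\qquad∎$$

**Corollary 3.2.** Let $I=[a,a+W]\subset[0,T]$ with $W\ge1$. Let $L\ge2W^4$ and $\mathcal S=\{|X_a|>L\}$. If $[s,s+r]\subset I$ and $r\le\sqrt W$, then
$$\mathbf E\big[|B_{s+r}-B_s|^2;\mathcal S\big]\le Cr.$$

*Proof.* For $r\le1$ this follows from (2.3), so let $r>1$. Suppose $f$ has mean zero and is supported in an interval $[a',b']\subset I$ of length at least $1$. On $\mathcal S$, either $|X_{a'}|>L/2$ or $|X_{a'}-X_a|>L/2$. The second event has probability at most $16W/L^2$ by Lemma 2.1. Proposition 3.1, Cauchy–Schwarz and (2.2) give
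$$\mathbf E[M_f^2;\mathcal S]\le C(1+W/L)\|f\|^2\le C\|f\|^2.$$
Apply this to each $f_i$ in (2.4), and bound $V(I)$ by (2.3). We obtain
$$\|V(J_0)\mathbf 1_{\mathcal S}\|_2\le Cr^{-1/2}+CW^{-1/4}\le Cr^{-1/2}.\qquad∎$$

## 4. Diffusive replicas cannot be far apart

Fix integers $n,N\ge1$ and a number $\delta\in(0,1]$. Put $\tau=4^n$, $W=N\tau$ and $I=[a,a+W]$.

### 4.1 Tame paths

For $1\le k\le n$, partition $I$ into *level-$k$ intervals* of length $4^k$. Partition $\mathbb R^d$ into *level-$k$ cubes*
$$h_k(z+[0,1)^d),\qquad z\in\mathbb Z^d,\qquad h_k=2^k\delta^{-1/2}.$$
A *level-$k$ box* is the product of such an interval and such a cube. These partitions are nested. Since $d\le2$, a level-$k$ box $Q$ has volume
$$|Q|\le16^k/\delta.\tag{4.1}$$
Level-$n$ boxes are called *cells*. We denote them by $R$ and index them by $(i,z)\in\{0,\dots,N-1\}\times\mathbb Z^d$.

For $J=[s,s+r]$, put
$$\omega_J(B)=\frac{|B_{s+r}-B_s|^2}{r}+\frac1{r^2}\int_J|B_t-B_s|^2dt.$$
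Let $\bar\omega_k$ be the average of $\omega_J$ over the level-$k$ intervals. Call $B$ *tame* if
$$\bar\omega_n+\frac1n\sum_{k=1}^n\bar\omega_k\le\frac1\delta.\tag{4.2}$$

For a level-$k$ box $Q$ and a cell $R$, define
$$o_Q(B)=4^{-k}\int_Q\varphi(x-B_t)\,dt\,dx,\qquad 
\Gamma_R(B)=\frac1n\sum_{k=1}^n4^{k-n}\sum_{\substack{Q\subset R\\ \text{level }k}}o_Q(B)^2.$$
The numbers $o_Q$ above a given level-$k$ interval sum to $1$. For each $k$, the level-$k$ boxes in $R$ satisfy $4^{k-n}\sum_{Q\subset R}o_Q=o_R$. Hence
$$\Gamma_R\le o_R,\qquad\sum_R\Gamma_R\le N.\tag{4.3}$$

We say that $B$ *occupies* $R$ if $o_R(B)>\delta^2$. Let $z_i$ be the index of the level-$n$ cube containing $B_{a+i\tau}$.

**Lemma 4.1.** A tame path satisfies the following.

(a) $\sum_R\Gamma_R\ge N/392$.

(b) $\sum_{i<N}|z_{i+1}-z_i|\le4N$ and $\sum_{i,z}o_{(i,z)}|z-z_i|^2\le20N$.

(c) $\sum_R\min(o_R,\delta^2)\le C\delta N$. In particular the path occupies at most $CN/\delta$ cells, and the unoccupied cells contribute at most $C\delta N$ to $\sum_R\Gamma_R$.

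(d) If $B,B'$ are both tame and $|B_a-B'_a|>20W\delta^{-3/2}$, then they occupy no common cell.

*Proof.* (a) Choose $k$ uniformly from $\{1,\dots,n\}$, and then choose a level-$k$ interval $J=[s,s+4^k]$ uniformly. The mean of $\sum_{Q\text{ above }J}o_Q^2$ equals $N^{-1}\sum_R\Gamma_R$.

By (4.2), $\omega_J\le2/\delta$ with probability at least $1/2$. For such $J$, the time average of $|B_t-B_s|^2$ is at most $2h_k^2$. So for at least half of the times in $J$, the function $\varphi(\cdot-B_t)$ is supported within distance $3h_k$ of $B_s$. This ball meets at most $49$ level-$k$ cubes. Cauchy–Schwarz gives $\sum_Qo_Q^2\ge1/196$.

(b) Let $J$ be the $i$-th level-$n$ interval. Then
$$|z_{i+1}-z_i|\le2+\sqrt{\delta\omega_J}\le3+\delta\omega_J.$$
If $\varphi(\cdot-B_t)$ charges the cube $z$, then $|z-z_i|\le3+|B_t-B_{a+i\tau}|/h_n$. Hence $\sum_zo_{(i,z)}|z-z_i|^2\le18+2\delta\omega_J$. Sum over $i$ and use $\delta\bar\omega_n\le1$.

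(c) There are at most $CN/\delta$ cells with $|z-z_i|^2\le1/\delta$, and each contributes at most $\delta^2$. By (b), the other cells contribute at most $20\delta N$. The last assertion uses (4.3).

(d) By (b), an occupied cell $(i,z)$ satisfies $|z-z_0|\le4N+\sqrt{20N}/\delta\le9N/\delta$. A common occupied cell therefore forces $|B_a-B'_a|\le20Nh_n/\delta\le20W\delta^{-3/2}$. ∎

### 4.2 The localization estimate

**Proposition 4.2.** Let $\pi$ be any deterministic probability measure on tame paths. Suppose that under $\pi$ the point $B_a$ lies in a fixed set covered by at most $e^{6N}$ unit cubes. Let $\hat\pi\propto e^{\beta H_I}\pi$. Then
$$\mathbb E\,\hat\pi^{\otimes2}\big(|X_a|>20W\delta^{-3/2}\big)\le C\Big(\delta+\frac1{\beta^2\sqrt n\,\delta^3}\Big).$$

*Proof.* We may assume that $\delta$ is smaller than a fixed constant, since otherwise the claim is trivial.

*Step 1: a quadratic form in each cell.* Put
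$$Y_R=\frac{\delta}{\sqrt n}\sum_{k=1}^n4^{k-n}16^{-k}\sum_{\substack{Q\subset R\\\text{level }k}}\big(\xi(Q)^2-|Q|\big).$$
These variables are independent for distinct cells. We have $\operatorname{Cov}(\xi(Q)^2,\xi(Q')^2)=2|Q\cap Q'|^2$. So for $k\le k'$, the covariance of the level-$k$ and level-$k'$ terms of $Y_R$ is
$$\frac{2\delta^2}{n}\,4^{-k-k'-2n}\,|R|\,|Q_k|\le\frac2n\,4^{k-k'}.$$
Here $Q_k$ is any level-$k$ box, and we used (4.1). Summing over $k,k'$ gives $\mathbb EY_R^2\le4$, so (G4) applies.

Let $w_R=\hat\pi(B\text{ occupies }R)$. We claim that
$$\mathbb E\sum_Rw_R|Y_R|\le CN/\delta.\tag{4.4}$$
For a sequence $\mathbf z=(z_i)$, set
$$\Xi(\mathbf z)=\sum_{i,z}\big(c_*|Y_{(i,z)}|-\delta|z-z_i|^2\big)_+.$$
By independence and (G4),
$$\mathbb Ee^{\Xi(\mathbf z)}\le\prod_{i,z}\big(1+2e^{-\delta|z-z_i|^2}\big)\le e^{CN/\delta}.$$
By Lemma 4.1(b) and the assumption on $B_a$, at most $e^{CN}$ sequences $\mathbf z$ can occur under $\pi$. Taking the maximum over these,
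$$\mathbb E\max_{\mathbf z}\Xi(\mathbf z)\le\log\sum_{\mathbf z}\mathbb Ee^{\Xi(\mathbf z)}\le CN/\delta.$$
Again by Lemma 4.1(b), the sum of $|z-z_i|^2$ over the cells occupied by a tame path is at most $20N/\delta^2$. Thus
$$c_*\sum_{R\text{ occupied}}|Y_R|\le20N/\delta+\max_{\mathbf z}\Xi(\mathbf z).$$
Averaging under $\hat\pi$ and then under $\mathbb P$ proves (4.4).

*Step 2: integration by parts in one cell.* Fix a cell $R$ with $0<\pi(B\text{ occupies }R)<1$. Write $w=w_R$ and $u=\log\frac w{1-w}$. Let subscripts $1$ and $0$ denote $\hat\pi$ conditioned on occupying $R$ and on not occupying $R$, respectively.

Let $\gamma(B)$ be the vector with coordinates $(4^{k-n}/n)^{1/2}o_Q(B)$, indexed by the boxes $Q\subset R$ of all levels $k$. Then $|\gamma|^2=\Gamma_R$. For $j=0,1$, put
$$m_j=\langle\gamma\rangle_j,\qquad \alpha_j=\langle\Gamma_R\rangle_j.$$
We have $|m_j|^2\le\alpha_j$, and $\alpha_0\le\delta^2$ by (4.3).

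For a level-$k$ box $Q$, we have $\partial_QH_I(B)=4^ko_Q(B)$. Hence
$$\partial_Qu=\beta4^k\big(\langle o_Q\rangle_1-\langle o_Q\rangle_0\big),\qquad
\partial_Q^2u=\beta^216^k\big(\operatorname{Var}_1o_Q-\operatorname{Var}_0o_Q\big).$$
For a smooth function $G$ with $G,G',G''$ bounded, (G3) now gives
$$\mathbb E[G(u)Y_R]=\beta^2\delta\sqrt n\;\mathbb E\Big[G'(u)\big(\alpha_1-|m_1|^2-\alpha_0+|m_0|^2\big)+G''(u)|m_1-m_0|^2\Big].\tag{4.5}$$

We choose
$$G(u)=\frac{1-(1-w)^\delta}{\delta},\qquad w=\frac{e^u}{1+e^u}.$$
Then $G'=w(1-w)^\delta$ and $G''=w(1-w)^{1+\delta}-\delta w^2(1-w)^\delta$. Since $x^{1+\delta}\ge x-\delta$ on $[0,1]$,
$$0\le G\le w/\delta,\qquad w(1-w)\le G'\le w,\qquad G''\ge w(1-w)-2\delta w.$$
We also have
$$\tfrac12|m_1|^2-\delta^2\le|m_1-m_0|^2\le2\alpha_1+2\delta^2.$$
So the expression in square brackets in (4.5) is at least
$$\begin{aligned}
&w(1-w)(\alpha_1-|m_1|^2)-w\delta^2+w(1-w)\big(\tfrac12|m_1|^2-\delta^2\big)-4\delta w(\alpha_1+\delta^2)\\
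&\qquad\ge\tfrac12w(1-w)\alpha_1-4\delta w\alpha_1-6\delta^2w.
\end{aligned}$$
Therefore
$$\tfrac12\mathbb E[w(1-w)\alpha_1]\le4\delta\,\mathbb E[w\alpha_1]+6\delta^2\,\mathbb Ew+\frac{\mathbb E[w|Y_R|]}{\beta^2\delta^2\sqrt n}.\tag{4.6}$$

*Step 3: summing over cells.* Observe that
$$w(1-w)\alpha_1=\int\Gamma_R(B)\,\mathbf 1_{\{B\text{ occupies }R,\ B'\text{ does not}\}}\,d\hat\pi^{\otimes2}.$$
This integral vanishes for the cells excluded in Step 2.

Sum (4.6) over $R$. Bound the three terms on the right by (4.3), Lemma 4.1(c) and (4.4), respectively. This gives
$$\mathbb E\int\sum_R\Gamma_R(B)\,\mathbf 1_{\{B\text{ occupies }R,\ B'\text{ does not}\}}\,d\hat\pi^{\otimes2}\le CN\Big(\delta+\frac1{\beta^2\sqrt n\,\delta^3}\Big).$$
If $|X_a|>20W\delta^{-3/2}$, then Lemma 4.1(a), (c) and (d) show that the inner sum is at least $N/392-C\delta N\ge cN$. The proposition follows. ∎

## 5. Few entry points matter

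Fix $T$ and $\beta$, and set
$$q(\ell)=\sup_{0\le s\le T}\mathbf P(|X_s|>\ell).$$
If the polymer is localized at some very large scale, then the noise in a window has little influence on its location at that scale. The next lemma makes this quantitative.

**Lemma 5.1.** Let $I=[a,a+W]\subset[0,T]$ and $2\le N\le W$. There is a random set $\mathcal A$, determined by the noise outside $I$ and covered by at most $e^{6N}$ unit cubes, such that
$$\mathbf P(B_a\notin\mathcal A)\le\frac CN+\frac{CW}N\big(q(e^N)+e^{-N}\big).$$

*Proof.* Take a grid of cubes $A_j$ of side $e^{2N}$, and put $w_j=\mu(B_a\in A_j)$. The probability that $B_a$ and $B'_a$ lie in different cubes is
$$\eta=\mathbb E\sum_jw_j(1-w_j).$$
By averaging over translates, we can fix the grid so that $\eta\le q(e^N)+2e^{-N}$.

Let $p_j$ be the conditional expectation of $w_j$ given the noise outside $I$. The gradient of $w_j$ with respect to the noise in $I$ is $\beta\operatorname{Cov}_\mu(\mathbf 1_{\{B_a\in A_j\}},\Phi_B)$. Its norm is at most $C\sqrt W\,w_j(1-w_j)$.

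Apply (G2) conditionally on the noise outside $I$, discarding any $w_j$ that vanishes identically. Since $w\log_+(w/p)\le w\log(w/p)+p$, we get
$$\mathbb E\sum_jw_j\log_+(w_j/p_j)\le CW\eta+1.$$

Let $\mathcal A$ be the union of the cubes with $p_j\ge e^{-N}$. There are at most $e^N$ of them, and each is covered by at most $e^{5N}$ unit cubes.

For any other cube, either $w_j\le1/2$, or $\log(w_j/p_j)\ge N-\log2\ge N/2$. In both cases
$$w_j\le2w_j(1-w_j)+\frac2N\,w_j\log_+(w_j/p_j).$$
Summing and taking expectations gives $\mathbf P(B_a\notin\mathcal A)\le2\eta+2(CW\eta+1)/N$. ∎

## 6. Proof of Theorem 1

Let
$$\Theta=\sup_{\ell\ge2}D(\ell)q(\ell).$$
Lemma 2.1 gives $q(\ell)\le4T/\ell^2$, so $\Theta$ is finite. We will show that for every $\ell\ge2$,
$$D(\ell)q(\ell)\le C+\Theta/2,\tag{6.1}$$
with $C$ independent of $T$. This implies $\Theta\le2C$, which is the first assertion.

Inequality (6.1) is trivial when $\ell$ is below a constant $\ell_0$, which we take large. For $\ell\ge\ell_0$, let $n$ be the largest integer with $4^{41n}\le\ell$. Thus $n$ is comparable to $\log\ell$. Put
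$$\tau=4^n,\qquad N=\tau^9,\qquad W=\tau^{10},\qquad\delta=(\beta^4n)^{-1/8}.$$
Then $D(\ell)\le C/\delta$, so (6.1) is also trivial if $\delta>1$. Assume $\delta\le1$. Since $\delta\ge cn^{-1/8}$, for large $\ell_0$ we have
$$\ell/2\ge\max\big(2W^4,\,20W\delta^{-3/2}\big),\qquad W/\ell^2+1/N+\tau e^{-N}\le C\delta.$$

Let $s\in[0,T]$. If $s\le W$, then $\mathbf P(|X_s|>\ell)\le4W/\ell^2\le C\delta$. Otherwise put $a=s-W$, $I=[a,s]$ and $\mathcal S=\{|X_a|>\ell/2\}$. By Lemma 2.1,
$$\mathbf P(|X_s|>\ell)\le\mathbf P(\mathcal S)+16W/\ell^2.$$

Take $\mathcal A$ from Lemma 5.1, and let $\mathcal T$ be the set of tame paths with $B_a\in\mathcal A$. Then
$$\mathbf P(\mathcal S)\le2\,\mathbf P(\mathcal S,\ B\text{ not tame})+2\,\mathbf P(B_a\notin\mathcal A)+\mathbf P(\mathcal S,\ B,B'\in\mathcal T).$$
We bound the three terms in turn.

*First term.* Since $\tau\le\sqrt W$, Corollary 3.2 gives $\mathbf E[\omega_J;\mathcal S]\le C$ for every interval $J$ of every level. By (4.2) and Markov's inequality, this term is at most $C\delta$.

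*Second term.* By Lemma 5.1, it is at most $C\delta+C\tau q(e^N)$.

*Third term.* Condition on the noise outside $I$. If $\nu_I(\mathcal T)=0$, there is no contribution. Otherwise $\pi=\nu_I(\cdot\mid\mathcal T)$ satisfies the hypotheses of Proposition 4.2, and $\hat\pi=\mu(\cdot\mid\mathcal T)$. Moreover,
$$\mu^{\otimes2}(\mathcal S,\ B,B'\in\mathcal T)\le\hat\pi^{\otimes2}(\mathcal S).$$
Since $\beta^2\sqrt n=\delta^{-4}$, Proposition 4.2 bounds this term by $C\delta$.

Taking the supremum over $s$, we obtain
$$q(\ell)\le C\delta+C\tau\,q(e^N)\le C\delta+C\Theta\,\tau(\beta^4N)^{-1/8}.$$
Multiplying by $D(\ell)\le C(\beta^4n)^{1/8}$ gives
$$D(\ell)q(\ell)\le C+C\Theta\,(n/4^n)^{1/8}.$$
For large $\ell_0$ this is (6.1).

For the second assertion, consider a coordinate $i$. The replica $B'^{\,i}_s$ lies on each side of the median $b^i_s$ with probability at least $1/2$. Hence
$$\mu(|B^i_s-b^i_s|>\ell)\le2\mu^{\otimes2}(|X_s|>\ell).$$
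Sum over the coordinates and take expectations. ∎

## 7. Superdiffusivity and height fluctuations

### Proof of Theorem 2

Let $f=e\mathbf 1_{[0,s]}$ in the free case and $f=e(\mathbf 1_{[0,s]}-s/T)$ in the pinned case. Then
$$M_f=e\cdot B_s,\qquad\|f\|^2=v,\qquad g_f(s)=ve.$$
Lemma 2.1, applied to each coordinate, gives $\mathbf E|X_s|^2\le4v$. By Cauchy–Schwarz and Theorem 1 with $\ell=2v^{1/4}$,
$$\mathbf E|X_s|\le\ell+\sqrt{4v\,q(\ell)}\le C\sqrt{v/D(v)}.\tag{7.1}$$

By the description of the tilted measure in §2, for all $\theta,x\in\mathbb R$,
$$\mathbb E\,\mu^{\theta f}(e\cdot B_s>x)=\mathbf P(e\cdot B_s>x-\theta v),\qquad
\mathbb E\int|X_s|\,d(\mu^{\theta f})^{\otimes2}=\mathbf E|X_s|.$$
In each environment,
$$\frac d{d\theta}\,\mu^{\theta f}(e\cdot B_s>x)=\operatorname{Cov}_{\mu^{\theta f}}\big(\mathbf 1_{\{e\cdot B_s>x\}},\,e\cdot B_s\big)\le\frac12\int|X_s|\,d(\mu^{\theta f})^{\otimes2}.$$
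Integrate over $0\le\theta\le r/v$ and take expectations. With (7.1), this gives for every $r>0$
$$\mathbf P(x-r<e\cdot B_s\le x)\le\frac r{2v}\,\mathbf E|X_s|\le\frac{Cr}{\sqrt{vD(v)}}.$$
This is the first claim. Taking $L$ to be a small multiple of $\sqrt{TD(T)}$ gives the bound on $\mathbf E|B_T|^2$. Taking $L=L_T$ gives the last claim. ∎

### Proof of Theorem 3

Let $f=e\mathbf 1_{[0,T]}$ and
$$F(\theta)=\log Z+\Lambda(\theta f)-\theta^2T/2.$$
By (2.1), $F(\theta)=\log Z(\xi^{\theta f})$, so $F$ is a smooth stationary process. It satisfies $F''\ge-T$. Its derivative $F'(0)=m:=\langle e\cdot B_T\rangle$ is integrable by (2.3).

Choose a smooth nondecreasing $\psi:\mathbb R\to[0,1]$ with $\psi'\ge1/(3K)$ on $[y-K,y+K]$. Then
$$(\psi(F)F')'\ge\psi'(F)F'^2-T.$$
Integrate over $\theta\in[0,1]$ and take expectations. The left side vanishes by stationarity, so
$$\mathbb E\big[m^2;\,|\log Z-y|\le K\big]\le3KT.$$

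By Theorem 2 and Lemma 2.1, for every $L>0$,
$$\mathbb P(|m|\le L)\le\mathbf P(|e\cdot B_T|\le2L)+\mathbf P(|e\cdot B_T-m|>L)\le\frac{CL}{\sqrt{TD(T)}}+\frac T{L^2}.$$
Combining the last two displays,
$$\mathbb P(|\log Z-y|\le K)\le\frac{CL}{\sqrt{TD(T)}}+\frac{4KT}{L^2}.$$
Take $L=\sqrt T\,K^{1/3}D(T)^{1/6}$. ∎

## References

[B+] Q. Berger, F. Caravenna, J. Clark, A. Dunlap, Y. Gu, Z. Liu, S. Nakajima, R. Sun, L.-C. Tsai, Z. Xie, N. Zygouras, *The critical 2D KPZ process*, arXiv:2610.31614.

[BC] E. Bates, S. Chatterjee, *The endpoint distribution of directed polymers*, Ann. Probab. 48 (2020).

[BCT] Q. Berger, F. Caravenna, N. Turchi, *Strong disorder for stochastic heat flow and 2D directed polymers*, arXiv:2508.02478.

[BM] Y. Bröker, C. Mukherjee, *Localization of the Gaussian multiplicative chaos in the Wiener space and the stochastic heat equation in strong disorder*, Ann. Appl. Probab. 29 (2019).

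[BN] Q. Berger, S. Nakajima, *Sharp behavior of the free energy for the two-dimensional directed polymer model*, arXiv:2605.30707.

[Bo] V. Bogachev, *Gaussian Measures*, AMS, 1998.

[BS] Y. Bakhtin, D. Seo, *Localization of directed polymers in continuous space*, Electron. J. Probab. 25 (2020).

[BTV] S. Bezerra, S. Tindel, F. Viens, *Superdiffusivity for a Brownian polymer in a continuous Gaussian environment*, Ann. Probab. 36 (2008).

[CET] G. Cannizzaro, D. Erhard, F. Toninelli, *The stationary AKPZ equation: logarithmic superdiffusivity*, Comm. Pure Appl. Math. 76 (2023).

[CH] P. Carmona, Y. Hu, *On the partition function of a directed polymer in a Gaussian random environment*, Probab. Theory Related Fields 124 (2002).

[CM] J. Clark, B. Mian, *Continuum polymer measures corresponding to the critical 2d stochastic heat flow*, arXiv preprint, September 2024.

[CN] F. Comets, V.-L. Nguyen, *Localization in log-gamma polymers with boundaries*, Probab. Theory Related Fields 166 (2016).

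[CSY] F. Comets, T. Shiga, N. Yoshida, *Directed polymers in a random environment: path localization and strong disorder*, Bernoulli 9 (2003).

[CSZ] F. Caravenna, R. Sun, N. Zygouras, *The critical 2d stochastic heat flow*, Invent. Math. 233 (2023).

[DZ] S. Das, W. Zhu, *Localization of the continuum directed random polymer*, arXiv:2203.03607.

[FH] D. Fisher, D. Huse, *Directed paths in a random potential*, Phys. Rev. B 43 (1991).

[GK] Y. Gu, T. Komorowski, *Fluctuations of the winding number of a directed polymer on a cylinder*, arXiv:2207.14091.

[J] S. Janson, *Gaussian Hilbert Spaces*, Cambridge University Press, 1997.

[L1] H. Lacoin, *New bounds for the free energy of directed polymers in dimension 1+1 and 1+2*, Comm. Math. Phys. 294 (2010).

[L2] H. Lacoin, *Influence of spatial correlation for directed polymers*, Ann. Probab. 39 (2011).

[LQSY] C. Landim, J. Quastel, M. Salmhofer, H.-T. Yau, *Superdiffusivity of asymmetric exclusion process in dimensions one and two*, Comm. Math. Phys. 244 (2004).

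[M] O. Mejane, *Upper bound of a volume exponent for directed polymers in a random environment*, Ann. Inst. H. Poincaré Probab. Statist. 40 (2004).

[P] M. Petermann, *Superdiffusivity of directed polymers in random environment*, Ph.D. thesis, Universität Zürich, 2000.

[SVBO] U. Schulz, J. Villain, E. Brézin, H. Orland, *Thermal fluctuations in some random field models*, J. Stat. Phys. 51 (1988).

[T] L.-C. Tsai, *Stochastic heat flow by moments*, arXiv:2410.14657.
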